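# Abundance in numerical codimension one in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a nef log canonical divisor of numerical dimension $n-1$ on a normal projective $n$-fold over $\overline{\mathbb F}_p$ has Iitaka dimension $n-1$. There is no restriction on $n$, on $p$, or on the singularities.

**Contents.** 1. Introduction. 2. Preliminaries. 3. Seshadri constants in positive characteristic. 4. Construction of an effective divisor. 5. Abundance theorem.

## 1. Introduction

The abundance conjecture predicts that the Iitaka dimension $\kappa$ of a nef log canonical divisor equals its numerical dimension $\nu$. For surfaces, the case $\nu=1$ requires one to produce a fibration from intersection numbers alone. In positive characteristic this goes back to Mumford [Mum69], and Tanaka [Tan20] proved abundance for log canonical surfaces over imperfect fields.

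For threefolds in characteristic $p>3$, the case $\nu=2$ is due to Z. Xu [Xu23], building on the non-vanishing theorem of Xu–Zhang [XZ19]. The case $\nu=1$ is treated in recent preprints of Bernasconi–Witaszek–Xu [BWX26] for $p>42$ and of OpenAI [Ope26b] for $p>3$; see also [Du26]. In characteristic zero, all dimensions are treated in [Ope26a]. The results for threefolds depend on resolution of singularities and on the minimal model program. As far as we know, no case with $0<\nu<\dim X$ has been settled in positive characteristic when $\dim X\geq4$.

We settle the case $\nu=\dim X-1$ over $\overline{\mathbb F}_p$ in every dimension.

**Theorem 1.1.** *Let $X$ be a normal projective variety of dimension $n\geq2$ over $\overline{\mathbb F}_p$. Let $\Delta$ be an effective $\mathbb Q$-divisor such that $K_X+\Delta$ is $\mathbb Q$-Cartier and nef. If $\nu(K_X+\Delta)=n-1$, then $\kappa(X,K_X+\Delta)=n-1$.*

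The pair need not be log canonical. The theorem follows from a criterion that applies to any nef divisor over any field of positive characteristic.

**Theorem 1.2.** *Let $X$ be a normal projective variety of dimension $n\geq2$ over a field $k$ of characteristic $p>0$. Let $L$ be a nef Cartier divisor satisfying the following conditions.*

1. *$\nu(L)=n-1$.*
2. *$K_X\cdot L^{n-1}\leq0$.*
3. *For every algebraically closed field $k'\supset k$ and every reduced one-dimensional closed subscheme $C\subset X_{k'}$ with $L|_C\equiv0$, the line bundle $L|_C$ is torsion.*

*Then $\kappa(X,L)=n-1$.*

Condition (3) is automatic over $\overline{\mathbb F}_p$. It also holds for the restriction of a nef divisor to the generic fibre of a morphism of projective varieties over $\overline{\mathbb F}_p$ (Lemma 2.7). In that case the base field is imperfect.

Neither (2) nor (3) can be dropped. For (2), see [Tot09, Theorem 6.1]. For (3), take $\mathcal O(1)$ on $\mathbb P(\mathcal O\oplus N)$, where $N$ is a non-torsion line bundle of degree zero on an elliptic curve. The non-split self-extension of $\mathcal O$ on an elliptic curve shows that Theorem 1.2 is false in characteristic zero.

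Theorem 1.2 also gives the expected numerical criterion for genus one fibrations on Calabi–Yau varieties (cf. [Kol15]) over $\overline{\mathbb F}_p$.

**Corollary 1.3.** *Let $X$ be a normal projective $n$-fold over $\overline{\mathbb F}_p$ with $n\geq2$ and $K_X\sim_{\mathbb Q}0$. If $L$ is nef and $\nu(L)=n-1$, then the Iitaka fibration of $L$ is almost holomorphic, and its generic fibre is a regular curve of arithmetic genus one.*

### 1.1. Sketch of the proof

Call a prime divisor $S$ *small* if $S\cdot L^{n-1}=0$. If small divisors move in a pencil, we apply induction to its members. So we assume that there is no such pencil and look for a contradiction.

#### 1.1.1. Finding a small divisor

Let $A$ be ample and put $H=cL+c^{1-n}A$ with $c\gg0$. The volume of $H$ is bounded, whereas every proper positive-dimensional subvariety through a very general point has large $H$-degree. A determinant argument shows that a certain $\mathbb P^1$-bundle over $X\times X$ has a polarisation of large volume and bounded Seshadri constant. This should force the bundle to be covered by subvarieties of bounded degree. These subvarieties, or their degenerations, then produce a small divisor.

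In characteristic zero, one passes from Seshadri constants to degrees by the method of [EKL95], which needs generic smoothness. Our substitute is Theorem 3.1. We replace the base locus $B_x$ attached to a point $x$ by the transposed locus $\{x\mid y\in B_x\}$. Differentiation in $x$ gives high multiplicity along the transposed locus, with no separability assumption.

#### 1.1.2. Producing sections

By induction, $L$ is abundant on a suitable small divisor $S$. If the $L$-trivial curves on $S$ have genus one, then $h^1(X,mL)$ grows at least like $m^{n-2}$. Riemann–Roch gives the same growth for $h^0(X,mL)$, provided that $(K_X^2+c_2)\cdot L^{n-2}\geq0$.

We prove this inequality by contracting only those families of $(-1)$-curves that are seen by $L^{n-2}$. This needs nothing beyond resolution of surfaces and Artin's contraction theorem. If the $L$-trivial curves on $S$ are rational, the inequality turns out to be strict, which again gives sections.

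**Remark 1.4.** The $\mathbb P^1$-bundle over $X\times X$, the Frobenius determinant vanishing along the diagonal, and the resulting correspondences are ideas from [Ope26a]; see the account in [HJL26]. The last step of the proof of Theorem 3.1 adapts [HJL26, Lemma 5.4]. The use of Riemann–Roch and $c_2$ follows the threefold arguments of [Kaw92] and [Xu23]. The main new ingredients are the transposition argument, the treatment of degenerating correspondences in Subsection 4.3, and the partial contractions of Subsection 5.2.

**Remark 1.5.** We prove $\kappa=\nu$, not semi-ampleness. We do not know whether Theorem 1.1 holds for log canonical pairs over transcendental fields without condition (3). The method does not reach $\nu\leq n-2$.

## 2. Preliminaries

### 2.1. Notation

Unless stated otherwise, varieties are integral and projective over an uncountable algebraically closed field $k$ of characteristic $p>0$. The letter $A$ denotes an ample Cartier divisor.

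For a normal variety $X$, we write $X^\circ$ for the smooth locus and $\Omega_X$ for the cotangent bundle of $X^\circ$. Bundles on $X^\circ$ are identified with their reflexive extensions. For products of $\dim X-1$ Cartier divisors, the symbol $\equiv$ means equality of degrees on all Weil divisors.

An *alteration* is a generically finite surjection from a smooth variety [dJ96]. We allow composition with Frobenius. The slope of a sheaf $\mathcal F$ with respect to a nef $\mathbb Q$-divisor $M$ is $c_1(\mathcal F)\cdot M^{\dim X-1}/\operatorname{rk}\mathcal F$.

For an ample $\mathbb Q$-divisor $M$ on a normal $n$-fold, $\varepsilon(M)$ is the Seshadri constant at a very general point $x$. If $t<\varepsilon(M)$, then $qM$ generates jets of order at most $tq$ at $x$ for all large multiples $q$ of a fixed integer. Intersecting on the blow-up of $x$ shows that every effective Weil divisor $D$ satisfies
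$$\operatorname{mult}_xD\leq D\cdot M^{n-1}/\varepsilon(M)^{n-1}.\tag{2.1}$$

### 2.2. Known results

We use the following results, all valid in characteristic $p$.

- Fujita's vanishing theorem, and its consequence $h^i(\mathcal F(mL))=O(m^{\dim\operatorname{Supp}\mathcal F-i})$ for nef $L$ [Laz04, Section 1.4.D].
- Fujita's approximation theorem [Tak07].
- The existence of the almost holomorphic nef reduction map [CTX15, Theorem 2.9].

We use the Hodge index theorem in the following form, obtained by pulling back to an alteration. Let $X$ be a normal $n$-fold, let $\Pi$ be a product of $n-2$ nef divisors, and let $N$ be nef with $N\cdot A\cdot\Pi>0$. If $D$ is Cartier and $D\cdot N\cdot\Pi=0$, then $D^2\cdot\Pi\leq0$. Equality implies $D\cdot\Pi\equiv\lambda N\cdot\Pi$ for some $\lambda$.

**Theorem 2.1** (Langer).

1. *Let $H$ be very ample on a normal $n$-fold. Let $\mathcal F$ be torsion-free of rank $r$ with $\mu_{\max}(\mathcal F)\leq\mu$, where $\mu\geq0$. Then*
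$$h^0(\mathcal F)\leq rH^n\binom{\mu/H^n+\log(r+1)+n}{n}.$$
2. *Let $M$ be nef on a smooth $n$-fold with $M^{n-1}\not\equiv0$. Then some Frobenius pull-back of any torsion-free sheaf has strongly semistable Harder–Narasimhan factors. Tensor products of strongly semistable sheaves are strongly semistable modulo torsion.*
3. *In the situation of (2), a strongly semistable torsion-free sheaf of rank $r$ satisfies*
$$(2rc_2-(r-1)c_1^2)\cdot M^{n-2}=(c_1^2-2r\operatorname{ch}_2)\cdot M^{n-2}\geq0.$$

*Proof.* See [Lan04b, Theorem 3.3] and [Lan04a, Theorems 2.7, 6.1 and 3.2]. ∎

**Theorem 2.2** (Miyaoka–Mori). *Let $L$ be a nef Cartier divisor on a normal $d$-fold $V$. If $K_V\cdot L^{d-1}<-2dL^d$, then $V$ is covered by $L$-trivial rational curves.*

*Proof.* Apply [Kol96, Theorem II.5.8] to general complete intersection curves for $L+\delta A$ with $0<\delta\ll1$. The resulting rational curves have $L$-degree less than one. ∎

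### 2.3. Nef divisors of numerical codimension one

In this subsection $X$ is a normal $n$-fold with $n\geq2$, and $L$ is a nef Cartier divisor with $\nu(L)=n-1$.

**Lemma 2.3.**

1. *If $L'$ is nef, $\nu(L')=n-1$, and $L+L'$ is not big, then $L'^{\,n-1}\equiv\lambda L^{n-1}$ for some $\lambda>0$.*
2. *If $G\neq0$ is an effective Cartier divisor, $L+G$ is nef, and $G\cdot L^{n-1}=0$, then $G\cdot L^{n-2}\equiv\lambda L^{n-1}$ for some $\lambda>0$.*

*Proof.* (1) By symmetry it suffices to compare $L$ with $N=L+L'$. For $\Pi=L^aN^{n-2-a}$, the Hodge index theorem shows that $N\cdot\Pi$ is a positive multiple of $L\cdot\Pi$. Now let $a$ vary.

(2) Let $i\leq n-2$ be maximal with $G\cdot L^iA^{n-1-i}>0$, and put $\Pi=L^iA^{n-2-i}$. Then $G\cdot L\cdot\Pi=0$ and $G^2\cdot\Pi=G\cdot(L+G)\cdot\Pi\geq0$. Hence $G\cdot\Pi\equiv\lambda L\cdot\Pi$. Intersecting with $A$ gives $\lambda>0$. Intersecting with $L$ gives $L^2\cdot\Pi=0$, so $i=n-2$. ∎

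**Lemma 2.4.** *If $n\geq3$ and $\mathcal F$ is torsion-free, then $h^i(X,\mathcal F(mL))=O(m^{n-3})$ for $i\geq2$.*

*Proof.* Only $i=2$ needs an argument. Let $Y$ be a general, sufficiently ample divisor and put $\mathcal G=\mathcal F(Y)|_Y$. By Fujita vanishing, $H^2(X,\mathcal F(mL))\simeq H^1(Y,\mathcal G(mL))$.

Since $L|_Y$ is big, a multiple of it is linearly equivalent to $A'+E$, with $A'$ sufficiently ample and $E$ effective. Fujita vanishing then gives $h^1(Y,\mathcal G(mL))\leq h^1(E,\mathcal G|_E(mL))=O(m^{n-3})$. ∎

**Lemma 2.5.** *Assume that $X$ is covered by $L$-trivial curves. Then the generic fibre $C$ of the nef reduction is a regular projective curve, and there is $e>0$ such that $D\cdot L^{n-1}=e\deg(D|_C)$ for all Weil divisors $D$.*

*Proof.* The base of the nef reduction has dimension at least $\nu(L)$, hence exactly $n-1$. Apply Lemma 2.3(1) on the normalised graph, with $L'$ the pull-back of an ample divisor on the base. ∎

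### 2.4. The torsion condition

**Definition 2.6.** A nef Cartier divisor $L$ *satisfies* (T) if it is torsion on every reduced one-dimensional closed subscheme on which it is numerically trivial.

Condition (T) is preserved by pull-back. In characteristic $p$, being torsion descends along finite universal homeomorphisms [Kee99, Lemma 1.4]. In particular, reducedness plays no role in the definition.

**Lemma 2.7.** *Let $L$ be a nef Cartier divisor on a projective variety $X$ over $\overline{\mathbb F}_p$. Then $L_{k'}$ satisfies* (T) *for every algebraically closed extension $k'$.*

*Proof.* Let $C\subset X_{k'}$ be reduced, connected, one-dimensional and $L$-trivial. Using the Hilbert scheme, we obtain $C$ as a geometric generic fibre of a flat family $f:\mathcal C\to B$ of subschemes of $X$. We may take $B$ normal and projective over $\overline{\mathbb F}_p$, and we may assume that $f$ has a section $\sigma$. All fibres are connected. They are $L$-trivial because $L$ is nef.

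Let $\Gamma\to B$ be a morphism from a smooth projective curve, and let $F$ be a fibre of $\mathcal C_\Gamma\to\Gamma$. Each component of $\mathcal C_\Gamma$ is a surface dominating $\Gamma$. On it, $L\equiv\lambda F$ by the Hodge index theorem. The number $\lambda$ is the same for all components, since the generic fibre is connected.

Thus $L-f^*\sigma^*L$ is numerically trivial on every $\mathcal C_\Gamma$, and hence on $\mathcal C$. Over $\overline{\mathbb F}_p$ such a line bundle is torsion [Kee99, Lemma 2.16]. ∎

**Lemma 2.8.** *Let $L$ be a nef Cartier divisor on a normal $n$-fold $X$, with $\nu(L)=n-1$ and satisfying* (T). *If $X$ is covered by $L$-trivial curves, then $\kappa(X,L)=n-1$.*

*Proof.* Take a family $f:Y\to B$ of $L$-trivial curves, with integral general member, such that $Y\to X$ is generically finite and surjective. By (T), uncountability and semicontinuity, a multiple of $L$ is trivial on the generic fibre.

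After flattening, altering $B$ and normalising, we may assume that $B$ is smooth, $Y$ is normal, and $f$ is equidimensional with connected fibres. On $Y$, the divisor $L$ is $f$-numerically trivial and $\mathbb Q$-linearly equivalent to a vertical divisor. Zariski's lemma over the codimension one points of $B$ gives $L\sim_{\mathbb Q}f^*D$. Then $D$ is nef with $\nu(D)=\dim B$, so it is big. ∎

### 2.5. Admissible pairs

**Definition 2.9.** A pair $(X,L)$ is *admissible* if $X$ is a normal variety of dimension $n\geq2$, and $L$ is a nef Cartier divisor satisfying (T) with $\nu(L)=n-1$ and $K_X\cdot L^{n-1}\leq0$.

A divisor is *small* if each of its components $S$ has $S\cdot L^{n-1}=0$. A *small pencil* is a non-constant rational function whose polar divisor is small.

Exceptional divisors over $X$ are small. Hence admissibility and the existence of a small pencil are unchanged by pull-back to a higher normal birational model.

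**Lemma 2.10.** *Let $(X,L)$ be admissible.*

1. *If there is a small pencil, then $X$ is covered by small prime divisors $S$. For $n\geq3$, they can be chosen so that the normalisation $(S^\nu,L|_{S^\nu})$ is admissible.*
2. *If there is no small pencil, then $K_X\cdot L^{n-1}=0$, and $L$ is big on every proper positive-dimensional subvariety through a very general point.*

*Proof.* (1) Resolve the pencil and take the Stein factorisation. We may then assume that $X$ is fibred over a curve, with small general fibre $S$. This fibre is integral because the base is a curve. Lemma 2.3(2) gives $S\cdot L^{n-2}\equiv\lambda L^{n-1}$ with $\lambda>0$, so $\nu(L|_S)=n-2$. Since $X$ is smooth at the codimension one points of $S$, adjunction gives
$$K_{S^\nu}\cdot L^{n-2}\leq K_X\cdot S\cdot L^{n-2}\leq0.$$

(2) If $K_X\cdot L^{n-1}<0$, then $h^0(mL)$ is unbounded by Riemann–Roch. This gives a small pencil.

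Suppose that the second assertion fails. Then there is a normal variety $Y$, generically finite and surjective over $X$, with a surjection $Y\to B$ such that $\dim B>0$ and $L$ is not big on a general fibre. Let $N$ be the pull-back of a very ample divisor on $B$. Then $L+N$ is not big, so $N\cdot L^{n-1}=0$. The push-forwards of members of $|N|$ give a small pencil. ∎

## 3. Seshadri constants in positive characteristic

We first relate Seshadri constants to degrees of subvarieties (Theorem 3.1). We then apply this to admissible pairs (Proposition 3.2).

### 3.1. Subvarieties of small degree

**Theorem 3.1.** *For $N\geq1$ and $a>0$ there is a constant $C=C(N,a)\geq1$ with the following property. Let $M$ be an ample $\mathbb Q$-divisor on a normal $N$-fold $Z$, and let $s>\varepsilon(M)$ be rational. Assume that, with respect to $M$,*
$$\mu_{\max}(\operatorname{Sym}^i\Omega_Z)\leq a\,i\,M^N/s\qquad\text{for all }i\geq0.$$
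*Then a very general point of $Z$ lies on a subvariety $W$ of some dimension $d\geq1$ with $M^d\cdot W\leq(Cs)^d$. The case $W=Z$ is allowed.*

*Proof.* Throughout, $q$ is sufficiently divisible. Put $V_q=H^0(Z,qM)$. For $x\in Z^\circ$, let $V_q(x,t)$ be the space of sections of multiplicity at least $tq$ at $x$. Let $B_x(t)$ be the common zero set of all the spaces $V_q(x,t)$.

For very general $x$, set
$$d(t)=\dim_xB_x(t),\qquad h(t)=\lim_q\frac{N!}{q^N}\dim\bigl(V_q/V_q(x,t)\bigr)>0.$$
Both functions are non-decreasing. Multiplication by a section of $2qM$ not vanishing at $x$ embeds $V_q/V_q(x,3t)$ in $V_{3q}/V_{3q}(x,t)$. Hence $h(3t)\leq3^Nh(t)$.

**Step 1.** *Choice of $t$.*

Put $b(t)=2+3at/s$ and $r(t)=\lfloor(6b(t))^N\rfloor+1$. Define $t_0=s$ and $t_{j+1}=8r(t_j)t_j$. The ratio $t_N/s$ depends only on $N$ and $a$.

Since $s>\varepsilon(M)$, we have $d(s)\geq1$. If $d(t_N)=N$, counting conditions gives $M^N\leq t_N^N$, and we take $W=Z$. Otherwise there is $t=t_j$ with $j<N$ such that
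$$1\leq d:=d(t)=d(8rt)<N,\qquad\text{where }r=r(t).$$
We fix this $t$ and write $b=b(t)$.

**Step 2.** *A very general point lies on a $d$-dimensional subvariety $W$ with the following property. The sections of multiplicity at least $2tq$ along $W$ have codimension at most $\bigl((3b)^Nh(t)+o(1)\bigr)q^N/N!$ in $V_q$.*

Let $U\subset V_q\otimes V_q$ be the space of sections $\sigma(x,y)$ on $Z\times Z$ that vanish to order at least $3tq$ along the diagonal of $Z^\circ$. Let $\mathcal I$ be the image of $V_q\otimes\mathcal O$ in the bundle of jets of $qM$ of order less than $3tq$. Its rank is $\rho_q=\dim(V_q/V_q(x,3t))$, and
$$(V_q\otimes V_q)/U\hookrightarrow H^0(Z^\circ,\mathcal I(qM)).$$

The jet bundle has a filtration with factors $\operatorname{Sym}^i\Omega_Z(qM)$, $i<3tq$. Therefore $\mu_{\max}(\mathcal I(qM))\leq bqM^N$. Since $\log\rho_q=o(q)$, Theorem 2.1(1) gives
$$\operatorname{codim}U\leq(b^N+o(1))\,\rho_q\dim V_q.$$

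For $y\in Z$, put $U_y=\{\sigma(\cdot,y)\mid\sigma\in U\}\subset V_q$. Evaluation at $\dim V_q$ general points $y_i$ identifies $V_q\otimes V_q$ with $\bigoplus_iV_q$, and it maps $U$ into $\bigoplus_iU_{y_i}$. Hence, for very general $y$,
$$\operatorname{codim}U_y\leq(b^N+o(1))\rho_q.\tag{3.1}$$

Take $\sigma\in U$ and $x\in Z^\circ$. Let $\partial$ be a Hasse derivative in the first variable, of order at most $2tq$, defined near $x$. Then $(\partial\sigma)(x,\cdot)\in V_q(x,t)$. It follows that
$$y\in B_x(t)\quad\Longrightarrow\quad\operatorname{mult}_x\sigma(\cdot,y)>2tq.\tag{3.2}$$

For very general $x$, the sets $B_x(t)$ are the fibres of one closed subset of $Z\times Z$. This subset has a component $\mathcal W$ of dimension $N+d$ containing the diagonal. In particular, $\mathcal W$ dominates both factors.

Let $(x,y)$ be a very general point of $\mathcal W$. Let $W$ be the component through $x$ of the fibre of $\mathcal W$ over $y$. Then $\dim W=d$. By (3.2), every element of $U_y$ has multiplicity at least $2tq$ along $W$. Now (3.1) proves Step 2.

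**Step 3.** *There are $i<r$ and very general points $x_1,\dots,x_i\in W$ such that every section of $qM$ with multiplicity at least $4tq$ at these points has multiplicity at least $2tq$ along $W$.*

Choose successively very general points $x_1,\dots,x_r$ of $W$. Each of them is very general in $Z$. Let $V_q^{(i)}=\bigcap_{j\leq i}V_q(x_j,2t)$, and put $e_i=\lim_qN!\,q^{-N}\operatorname{codim}V_q^{(i)}$. These limits exist because volumes are limits.

By Step 2, $e_r\leq(3b)^Nh(t)$. By the choice of $r$, some $i<r$ satisfies
$$e_{i+1}-e_i<2^{-N}h(t).$$

Suppose that $f\in V_q$ has multiplicity at least $4tq$ at $x_1,\dots,x_i$ and less than $2tq$ at $x_{i+1}$. The kernel of the map
$$V_{lq}\to V^{(i)}_{2lq}/V^{(i+1)}_{2lq},\qquad g\mapsto f^lg,$$
is contained in $V_{lq}(x_{i+1},2t)$. Letting $l\to\infty$, we get $e_{i+1}-e_i\geq2^{-N}h(2t)$, a contradiction. Since $x_{i+1}$ is very general in $W$, Step 3 follows.

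**Step 4.** *The degree of $W$.*

Let $\mathfrak a_q$ be the base ideal of the space $\bigcap_{j\leq i}V_q(x_j,4t)$. Taking products of sections shows that its zero set lies in $\bigcup_jB_{x_j}(8rt)$ for $q$ sufficiently divisible. We have $x_j\in W$ and $d(8rt)=d$. Hence $W$ is an irreducible component of this zero set. By Step 3, the Hilbert–Samuel multiplicity of $\mathfrak a_q$ at the generic point of $W$ is at least $(2tq)^{N-d}$.

On the blow-up of $x_1,\dots,x_i$, with exceptional divisors $E_j$, the divisor $M-8t\sum E_j$ is $\mathbb Q$-effective. So $M-4t\sum E_j$ is big. Its volume is at least $M^N-r(4t)^N$.

On the blow-up of $\mathfrak a_q$, write $\mathfrak a_q\mathcal O=\mathcal O(-qE)$ and $M'=M-E$. Then $M'$ is nef. By Fujita approximation, we can choose $q$ with $M'^N\geq M^N-(4^Nr+1)t^N$. Therefore
$$(4^Nr+1)t^N\geq\sum_{l=0}^{N-1}E\cdot M^l\cdot M'^{\,N-1-l}\geq E\cdot M^d\cdot M'^{\,N-1-d}\geq(2t)^{N-d}M^d\cdot W.$$
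In the last inequality we kept only the components of $E$ that map onto $W$. Since $t/s$ is bounded in terms of $N$ and $a$, the theorem follows. ∎

### 3.2. Pairs without small pencils

**Proposition 3.2.** *Let $(X,L)$ be an admissible pair of dimension $n$ without small pencils. For an integer $c>0$, put $H_c=cL+c^{1-n}A$.*

1. *Let $g:Y\to X$ be an alteration. Let $\mathcal E$ be a torsion-free sheaf that agrees with $g^*\Omega_X$ outside a closed set whose divisorial components are small. Then $\mathcal E$ is strongly semistable of slope zero with respect to $g^*L$.*
2. *There is $C_1$ such that $\mu_{\max}(\operatorname{Sym}^i\Omega_X)\leq C_1i\delta$ with respect to $L+\delta A$, for all $i\geq0$ and $0<\delta\leq1$.*
3. *There is $\varepsilon_0>0$ such that $\varepsilon(H_c)\geq\varepsilon_0$ for all $c\gg0$.*
4. *There is an integer $b\geq1$ such that $K_X+bH_c$ is $\mathbb Q$-linearly equivalent to an effective divisor for all $c\gg0$.*

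*Proof.* By Lemma 2.10(2), a subvariety $W$ of dimension $0<d<n$ through a very general point satisfies
$$L^d\cdot W\geq1.\tag{3.3}$$

(1) Put $M=L+\delta A$ with $\delta>0$ rational. We first show that
$$\varepsilon(M)/\delta\to\infty\qquad(\delta\to0).\tag{3.4}$$
Embed $\Omega_X$ in a sum of copies of $\mathcal O(a_0A)$. Then $\mu_{\max}(\operatorname{Sym}^i\Omega_X)\leq a_0iM^n/\delta$. Suppose that $\varepsilon(M)<\lambda\delta$ for a fixed integer $\lambda$. Theorem 3.1 gives $W$ with $M^d\cdot W\leq(C(n,a_0\lambda)\lambda\delta)^d$. For small $\delta$, this contradicts (3.3) if $d<n$, and it contradicts $M^n\geq\delta$ if $d=n$. This proves (3.4).

The sheaf $\mathcal E$ has degree zero by Lemma 2.10(2). Since $g$ may be composed with Frobenius, it suffices to prove semistability. Suppose that $\mathcal F\subset\mathcal E$ is saturated and has positive degree. We work on the open set where $\mathcal E=g^*\Omega_X$ and $\mathcal F$ is a subbundle. Its complement does not affect degrees.

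Pull back to $Y$ the algebra of jets of order less than $2l$. Let $I$ be its augmentation ideal, so that $I/I^2=\mathcal E$. Let $J\subset I$ be the inverse image of $\mathcal F$. Let $\mathcal Q$ be the pulled-back bundle of jets of $qM$, taken modulo $J^l$. In local coordinates adapted to $\mathcal F$, one sees that $\mathcal Q$ has a filtration with factors
$$\operatorname{Sym}^i\mathcal F\otimes\operatorname{Sym}^j(\mathcal E/\mathcal F)\otimes g^*(qM),\qquad2i+j<2l.$$

Among the corresponding monomials, a coordinate from $\mathcal F$ has mean exponent $l/(n+1)+o(l)$. Each other coordinate has mean exponent $2l/(n+1)+o(l)$. As $\deg(\mathcal E/\mathcal F)=-\deg\mathcal F$, we get
$$\mu(\mathcal Q)=q\delta\,g^*A\cdot(g^*L)^{n-1}-\frac{l}{n+1}\deg\mathcal F+o(l).$$

Let $q\to\infty$ with $l/q\to\varepsilon(M)/4$. Then $\mathcal Q$ is generically generated by global sections, so $\mu(\mathcal Q)\geq0$. This bounds $\varepsilon(M)/\delta$, contrary to (3.4).

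(2) Fix $Y$ and $\mathcal E$ as in (1). Embed $\mathcal E$ in a sum of line bundles and expand $(L+\delta A)^{n-1}$. By (1), every subsheaf of $F^{e*}\mathcal E$ has slope at most $C_1p^e\delta$ with respect to $g^*(L+\delta A)$, where $C_1$ is independent of $e$ and $\delta$. By Theorem 2.1(2), $\mu_{\max}(\operatorname{Sym}^i\mathcal E)\leq C_1i\delta$. Pulling back subsheaves from $X^\circ$ proves (2).

(3) By (2), we have $\mu_{\max}(\operatorname{Sym}^i\Omega_X)\leq C_1i/c$ with respect to $H_c$. Also $H_c^n\geq1$. Choose a rational number $0<\varepsilon_0<1/C(n,1)$. If $c\geq C_1$ and $\varepsilon(H_c)<\varepsilon_0$, Theorem 3.1 gives $W$ with $H_c^d\cdot W<1$. This is impossible by (3.3).

(4) By (3), the bundle of jets of $qH_c$ of order at most $l=\varepsilon_0q/2$ is generically generated for $q$ sufficiently divisible. So its determinant is effective. This determinant is a positive multiple of $qH_c+\frac{l}{n+1}K_X$. ∎

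## 4. Construction of an effective divisor

The aim of this section is the following result, which takes the place of a non-vanishing theorem.

**Theorem 4.1.** *Let $(X,L)$ be an admissible pair of dimension $n$ without small pencils. Then there are an admissible pair $(X',L')$ of dimension $n$ without small pencils, and an effective Cartier divisor $G\neq0$ on $X'$, such that $L'+G$ is nef and $G\cdot L'^{\,n-1}=0$.*

We fix $(X,L)$ as in the theorem.

### 4.1. A sufficient condition

**Lemma 4.2.** *Let $u:W\to X$ be a generically finite surjection from a normal variety, and put $\alpha=u^*(aL)$ for an integer $a>0$. Let $\beta$ be a nef Cartier divisor on $W$ satisfying* (T). *Let $G_1,G_2$ be disjoint effective Cartier divisors such that*
$$\xi:=\alpha+G_1\sim\beta+G_2,\qquad\xi\cdot\alpha^{n-1}=0.$$
*If $G_1+G_2\neq0$, then the conclusion of Theorem 4.1 holds.*

*Proof.* No curve lies in both $G_1$ and $G_2$, so $\xi$ is nef.

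We check that $\alpha+\beta+\xi$ satisfies (T). Let $C$ be a connected one-dimensional subscheme on which it is numerically trivial. Then $\alpha$, $\beta$, $\xi$ and $G_1$ are numerically trivial on $C$. Thus $C$ is either disjoint from $G_1$ or supported in $G_1$, and in the latter case it is disjoint from $G_2$. So $\xi|_C$ is isomorphic to $\alpha|_C$ or to $\beta|_C$, and both are torsion.

By flattening, there is a normal birational model $X'\to X$ over which the strict transform $W'$ of $W$ is finite and flat. The norm $\operatorname{Nm}$ from $W'$ to $X'$ commutes with base change. It preserves nefness, condition (T), and non-zero effective Cartier divisors. Put
$$L'=\operatorname{Nm}(\alpha+\beta+\xi),\qquad G=\operatorname{Nm}(G_1+G_2).$$

Then $L'+G\sim3\operatorname{Nm}(\xi)$ is nef. It is not big, since $\operatorname{Nm}(\xi)\cdot L^{n-1}=0$. Hence $L'$ is not big and $G\cdot L'^{\,n-1}=0$. Since $L'-L$ is nef, we have $\nu(L')=n-1$. By Lemma 2.3(1), $L'^{\,n-1}$ is a positive multiple of $L^{n-1}$. Thus $(X',L')$ is admissible and has no small pencil. ∎

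### 4.2. A projective bundle over $X\times X$

Subscripts $1,2$ denote pull-back from the two factors of $X\times X$. Let
$$\pi=(u,v):Z=\mathbb P(\mathcal O(L_1)\oplus\mathcal O(L_2))\to X\times X,$$
and let $\xi$ be the nef tautological divisor. There are disjoint sections $Z_1\sim\xi-L_1$ and $Z_2\sim\xi-L_2$. Their complement $Z^\times$ is a $\mathbb G_m$-torsor over $X\times X$.

For positive integers $m$ and $c$, put
$$H=H_c,\qquad M=H_1+H_2+m\xi.$$
Then $M$ is ample. Fix $v_0$ such that $1\leq H^n\leq v_0$ for all $c$. Both $L\cdot H^{n-1}$ and $K_X\cdot H^{n-1}$ are $O(1/c)$.

**Lemma 4.3.** *Fix $m$ and $s>0$. For $c\gg0$, we have $\mu_{\max}(\operatorname{Sym}^i\Omega_Z)\leq iM^{2n+1}/s$ for all $i$.*

*Proof.* We have $\Omega_{Z/X\times X}=\mathcal O(-Z_1-Z_2)\subset\mathcal O$. So it suffices to bound $\mu_{\max}(\pi^*\mathcal S)$, where $\mathcal S=\operatorname{Sym}^j\Omega_X\boxtimes\operatorname{Sym}^{j'}\Omega_X$ and $j+j'\leq i$.

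The maximal destabilising subsheaf is saturated and $\mathbb G_m$-invariant. Hence it equals $\pi^*\mathcal F$ for some $\mathcal F\subset\mathcal S$. The projective bundle formula gives
$$\pi_*(M^{2n})=2nm\int_0^1\bigl((H+mtL)_1+(H+m(1-t)L)_2\bigr)^{2n-1}dt.$$

Thus the slope of $\pi^*\mathcal F$ is an integral of the slopes of $\mathcal F$ on general slices $X\times\{y\}$ and $\{x\}\times X$. These slopes are taken with respect to divisors $H+m'L$ with $0\leq m'\leq m$. The weights are positive and stay bounded as $c\to\infty$. By Proposition 3.2(2), each such slope is at most a constant times $i/c$. Since $M^{2n+1}\geq1$, the lemma follows. ∎

**Proposition 4.4.** *There is an integer $s$, independent of $m$, such that $\varepsilon(M)<s$ whenever $c$ is sufficiently large in terms of $m$.*

*Proof.* Choose an integer $\ell$ with
$$\ell^n>4\cdot3^n(n+1)^{n+1}v_0,\qquad\ell\,\varepsilon_0^{n-1}>4v_0.$$
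Put $s=(2n+2)\ell$, and suppose that $\varepsilon(M)\geq s$. For fixed $m$ and $c$, let $Q=p^e\to\infty$, and choose multiples $q$ of a suitable fixed integer with $Q/q\to\ell$.

We work on the part of $Z^\times$ over $X^\circ\times X^\circ$. There $\mathcal V=F^e_*\mathcal O(qM)$ is a bundle of rank $R=Q^{2n+1}$. Its fibre at $z$ is $\mathcal O(qM)\otimes\mathcal O/\mathfrak m_z^{[Q]}$. Since $\mathfrak m_z^{(2n+1)Q}\subset\mathfrak m_z^{[Q]}$, the space
$$H^0(Z,qM)=\bigoplus_{j=0}^{qm}H^0(X,qH+jL)\otimes H^0(X,qH+(qm-j)L)$$
generates $\mathcal V$ generically. Choose $R$ sections, each lying in one summand, whose determinant $\theta\in H^0(\det\mathcal V)$ is non-zero.

**Step 1.** *The section $\theta$ has multiplicity at least $R/2$ at every point over the diagonal.*

The torsor $Z^\times$ is trivial over the diagonal. Hence such a point $z$ lies on a constant section $\Gamma\simeq X^\circ$. This section has codimension $n+1$. Its conormal bundle is an extension of $\mathcal O$ by $\Omega_X$, and $M|_\Gamma=2H+mL$.

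Evaluation in the fibre of $\mathcal V$ at $z$ factors through the global sections of $qM$ modulo $I_\Gamma^{(n+1)Q}$. Its rank is therefore at most
$$\sum_{i+j<(n+1)Q}h^0\bigl(X^\circ,\operatorname{Sym}^i\Omega_X(2qH+qmL)\bigr).$$

The ranks of these sheaves add up to at most $((n+1)Q)^{n+1}$. By Proposition 3.2(2), their maximal slopes with respect to $H$ are at most $3qH^n$ for $c\gg0$. By Theorem 2.1(1), the sum is at most
$$(1+o(1))\,((n+1)Q)^{n+1}(3q)^nv_0<R/2.$$
So the matrix defining $\theta$ has corank at least $R/2$ at $z$. This proves Step 1.

**Step 2.** *The contradiction.*

The bundle $F^{e*}\mathcal V$ is the bundle of jets of $qM$ modulo the $Q$-th Frobenius power of the ideal of the diagonal of $Z$. It is filtered by the truncated symmetric powers of $\Omega_Z$, twisted by $qM$. Hence its determinant is $R\bigl(qM+\frac{Q-1}2K_Z\bigr)$. This description is $\mathbb G_m$-equivariant, and $K_{Z^\times}=\pi^*K_{X\times X}$ equivariantly.

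The section $F^{e*}\theta$ is a $\mathbb G_m$-eigenvector. Its divisor is therefore the pull-back of an effective divisor
$$D\sim R\Bigl(q(H_1+H_2)+\tfrac{Q-1}2K_{X\times X}\Bigr)+wL_1+(Rqm-w)L_2,\qquad0\leq w\leq Rqm.$$
Frobenius pull-back multiplies multiplicities by $Q$. By Step 1, $D$ has multiplicity at least $QR/2$ along the diagonal.

Restrict $D$ to $\{x\}\times X$ for very general $x$. By (2.1) and Proposition 3.2(3),
$$\tfrac12Q\,\varepsilon_0^{n-1}\leq qH^n+qm\,L\cdot H^{n-1}+Q\,|K_X\cdot H^{n-1}|\leq2qv_0$$
for $c\gg0$. This contradicts the choice of $\ell$. ∎

### 4.3. Proof of Theorem 4.1

Suppose that the conclusion of Theorem 4.1 fails. Then $G_1=G_2=0$ whenever the other hypotheses of Lemma 4.2 are satisfied.

**Step 1.** *A very general point of $Z$ lies on an $n$-dimensional projective subvariety $W\subset Z^\times$ that dominates both factors of $X\times X$.*

Take $s$ from Proposition 4.4 and put $C_0=(C(2n+1,1)s)^{2n+1}$. Fix $m>C_0$, and then take $c\gg0$. By Lemma 4.3 and Theorem 3.1, a very general point lies on a subvariety $W$ of dimension $d\geq1$ with $M^d\cdot W\leq C_0$.

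Put $i=\dim u(W)$. Let $\Phi\subset X$ be a very general fibre of $\pi(W)\to u(W)$, and put $j=\dim\Phi$. Then
$$M^d\cdot W\geq(H^i\cdot u(W))\,(H^j\cdot\Phi).$$
If $W$ is a union of fibres of $\pi$, the right-hand side can be multiplied by $m$. Each factor is at least $1$. By (3.3), it is at least $c$ unless the corresponding dimension is $0$ or $n$.

Hence $W\to\pi(W)$ is generically finite and $i,j\in\{0,n\}$. The same holds with $v$ in place of $u$. If $\pi(W)=X\times X$, we replace $W$ by a component of a very general fibre of $u|_W$, which still has degree at most $C_0$.

Up to symmetry, we may now assume that $\dim W=n$, that $v|_W$ is dominant, and that $u|_W$ is constant or dominant. The inequality $c^{n-1}\xi\cdot L_2^{n-1}\cdot W\leq C_0$ forces $\xi\cdot L_2^{n-1}\cdot W=0$.

Apply Lemma 4.2 on the normalisation of $W$, with $\alpha=L_2$ and $\beta=L_1$. It shows that $W$ is disjoint from $Z_1$ and $Z_2$. In particular $L_1|_W\sim L_2|_W$, so $u|_W$ is not constant. This proves Step 1.

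By Step 1 and uncountability, such subvarieties form a family covering $Z$. Choose a one-parameter subfamily whose images in $X\times X$ vary, then compactify and normalise. We obtain a normal $(n+1)$-fold $Y$, a surjection $Y\to B$ onto a smooth curve, and a morphism $Y\to Z$. The map $(u,v):Y\to X\times X$ is generically finite onto its image.

On $Y$, put $\alpha=u^*L$, $\beta=v^*L$ and $N=u^*A+v^*A$. Then $\alpha-\beta\sim V$, where $V=(Z_2-Z_1)|_Y$ is a Cartier divisor supported in fibres over $B$. Call a component of a fibre *dominant* if it dominates $X$ under $u$ or under $v$.

**Step 2.** *If $E$ is a dominant component of a fibre $F$, then $\alpha|_E\equiv\beta|_E$.*

We may assume that $u|_E$ is dominant. Choose integers $a>0$ and $b$ such that $E$ does not occur in $D=aV-bF$. After blowing up the fractional ideal $\mathcal O+\mathcal O(D)$, we can write $D=G_2-G_1$. Here $G_1,G_2$ are disjoint effective vertical Cartier divisors, and neither contains the strict transform $E'$ of $E$.

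On the pull-back of $F$ we have $a\alpha+G_1\sim a\beta+G_2$, so this divisor is nef there. Its intersection with $\alpha^{n-1}$ vanishes on a general fibre. Therefore it vanishes on each component of the pull-back of $F$, and in particular on $E'$. By Lemma 4.2, $G_1$ and $G_2$ restrict to zero on the normalisation of $E'$. This proves Step 2.

**Step 3.** *If $E$ is a non-dominant component of a fibre $F$, then $(\alpha+\beta)^{n-1}\cdot N\cdot E=0$.*

Computing on a general fibre, we get
$$(\alpha+\beta)^{n-1}\cdot u^*A\cdot F=(2\alpha)^{n-1}\cdot u^*A\cdot F.$$
By Step 2, dominant components contribute equally to the two sides. The other components contribute zero on the right and non-negative amounts on the left. These amounts must therefore vanish. The same argument applies to $v^*A$.

**Step 4.** *The contradiction.*

Put $e_i=\alpha^i\cdot\beta^{n-i}\cdot N$ for $0\leq i\leq n$. Steps 2 and 3, applied to the components of $V$, give
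$$e_{i+1}-2e_i+e_{i-1}=(\alpha-\beta)\cdot\alpha^{i-1}\cdot\beta^{n-1-i}\cdot N\cdot V=0$$
for $0<i<n$. Since $L^n=0$, we have $e_0=e_n=0$. Hence every $e_i$ is zero.

On the other hand, let $\Gamma$ be a very general fibre of $u:Y\to X$. Then $v(\Gamma)$ contains a curve through a very general point of $X$. By (3.3),
$$e_{n-1}\geq(L^{n-1}\cdot A)(\beta\cdot\Gamma)>0.$$
This contradiction proves Theorem 4.1. ∎

## 5. Abundance theorem

We show that every admissible pair is covered by $L$-trivial curves (Theorem 5.6). Subsection 5.1 starts the induction, and Subsection 5.2 provides the Chern class inequality for the inductive step.

### 5.1. Surfaces

**Proposition 5.1.** *An admissible surface $(X,L)$ is covered by $L$-trivial curves.*

*Proof.* We may assume that $X$ is smooth. By Lemma 2.10, we may also assume that $K_X\cdot L=0$. Contract all $L$-trivial $(-1)$-curves. This preserves (T), because being torsion descends along proper surjections with connected fibres.

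We may assume that $X$ has no $L$-trivial ruling. Then $K_X+3L$ is nef by the cone theorem. By the Hodge index theorem, $K_X\equiv\lambda L$ for some $\lambda$.

If $\chi(\mathcal O_X)>0$, Riemann–Roch gives $D\in|mL|$ for some $m>0$. Each component of $D$ has degree zero against $K_X$ and $D$, and $\mathcal O_D(D)$ is torsion by (T). Such a divisor is semi-ample by [Tan20, Proposition 3.1].

Now assume that $\chi(\mathcal O_X)\leq0$. If $\lambda>0$, we apply abundance for surfaces. If $\lambda=0$, then $X$ is abelian, hyperelliptic or quasi-hyperelliptic. In the abelian case, the kernel of $\varphi_L:X\to\operatorname{Pic}^0X$ contains an $L$-trivial elliptic curve, and we translate it. In the other two cases, the two boundary rays of the nef cone are spanned by fibre classes.

If $\lambda<0$, then $X$ is birationally ruled with $K_X^2=0\geq\chi(\mathcal O_X)$. So $X$ is a $\mathbb P^1$-bundle over an elliptic curve, and $-K_X$ is nef. After an isogeny of the base, it is the projectivisation of an extension of line bundles of degree zero. Pulling back by $[p]$ splits this extension.

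We obtain $\mathbb P(\mathcal O\oplus N)$, whose two distinguished sections are $L$-trivial. By (T), $L$ is torsion on both, so $N$ is torsion. After a further isogeny the surface is a product, and the horizontal curves are $L$-trivial. ∎

### 5.2. Partial contractions

**Notation 5.2.** Let $(X,L)$ be an admissible pair of dimension $n\geq3$ without small pencils. Call a scheme point $x\in X$ *relevant* if $\nu(L|_{\overline{\{x\}}})\geq n-2$. We assume that $X$ is smooth at every relevant point.

This can be arranged by a birational pull-back. Indeed, Lipman's theorem [Lip78], applied to the finitely many singular local rings of dimension two, gives a normal projective model that is smooth over the complement of a closed set of dimension at most $n-3$.

Let $U\subset X^\circ$ be an open set containing all relevant points. Then $L^{n-2}$ vanishes on every $(n-2)$-cycle supported outside $U$. Hence $\zeta\cdot L^{n-2}$ is well defined for $\zeta\in\mathrm{CH}^2(U)$. Up to the degree of the map, it can be computed on any alteration.

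For Weil divisors we put
$$\langle D,D'\rangle=D|_U\cdot D'|_U\cdot L^{n-2}.$$
The Hodge index theorem applies to this form. We have $\langle D,S\rangle\geq0$ when $D$ is effective and does not contain the prime divisor $S$.

**Definition 5.3.** A *partial contraction* is a proper birational morphism $\pi:U\to U'$ to a smooth separated algebraic space of finite type over $k$, such that:

- $U\subset X^\circ$ is open and contains all relevant points;
- every curve contracted by $\pi$ is $L$-trivial;
- the generic point of every $\pi$-exceptional prime divisor is relevant.

For a Weil divisor $D$, we put $D^*=\pi^*\pi_*(D|_U)$. We also put $\mathcal E_\pi=\pi^*\Omega_{U'}$ and $K_\pi=K_X^*=c_1(\mathcal E_\pi)$.

Since the fibres of $\pi$ are proper and $L$-trivial, the image of a relevant point has codimension at most two. It follows that an exceptional prime divisor $E$ is small, that $\dim\pi(E\cap U)=n-2$, and that $\pi$ contracts the general fibres of the nef reduction of $E^\nu$. By Lemma 2.5, $\langle D^*,E\rangle=0$. Hence
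$$\langle D^*,D'\rangle=\langle D^*,D'^*\rangle=\langle D,D'^*\rangle.$$

**Lemma 5.4.** *Let $\pi$ be a partial contraction.*

1. *If $x$ is relevant and $\pi(x')=\pi(x)$, then $x'$ is relevant.*
2. *A non-exceptional prime divisor $S$ meeting $U$ satisfies $K_{S^\nu}\cdot L^{n-2}\leq\langle K_\pi+S^*,S\rangle$.*

*Proof.* (1) Assume that $x'\neq x$. Since $U'$ is smooth, $x'$ lies on an exceptional prime divisor $E$. The point $\pi(x')$ has codimension at most two, so it is the generic point of the image of $E$. Thus $x'$ lies in the image of the generic fibre of the nef reduction of $E^\nu$. Such points are relevant by Lemma 2.5.

(2) Let $S'\subset U'$ be the image of $S\cap U$. No prime divisor of $S^\nu$ with positive $L^{n-2}$-degree is contracted in $S'$. At its generic point, $S^\nu\to S'$ therefore agrees with the normalisation. The inequality follows from adjunction on $U'$ and the effectivity of the conductor. ∎

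**Proposition 5.5.** *There is a partial contraction $\pi$ such that $\langle K_\pi,K_\pi\rangle=0$ and*
$$(K_X^2+c_2(\Omega_X))\cdot L^{n-2}=c_2(\mathcal E_\pi)\cdot L^{n-2}\geq0.$$
*The inequality is strict if some non-exceptional prime divisor $S$ with $\nu(L|_S)=n-2$ is covered by $L$-trivial rational curves.*

*Proof.* Consider the partial contractions that satisfy
$$(c_1^2+c_2)(\mathcal E_\pi)\cdot L^{n-2}=(K_X^2+c_2(\Omega_X))\cdot L^{n-2}.\tag{5.1}$$
The identity of $X^\circ$ is one of them. Since $\langle K_\pi,L\rangle=0$, the number $\langle K_\pi,K_\pi\rangle$ is a non-positive integer. Choose $\pi$ so that it is maximal. In Steps 1 and 2 we suppose that it is negative.

**Step 1.** *There is a non-exceptional prime divisor $S$, covered by $L$-trivial curves, such that $\langle K_\pi,S\rangle<0$ and $\langle S^*,S\rangle<0$.*

By Proposition 3.2(4), there is an effective divisor $R\sim_{\mathbb Q}K_X+bH_c$. For $c\gg0$,
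$$\langle R^*,R^*\rangle=\langle K_\pi,K_\pi\rangle+O(c^{2-n})<0.$$
So $\langle R^*,S\rangle<0$ for some non-exceptional component $S$ of $R$. For any other prime divisor $D$, the divisor $D^*$ is effective and does not contain $S$. Hence $\langle S^*,S\rangle<0$. Moreover,
$$\langle K_\pi,S\rangle<-b\langle H_c^*,S\rangle\leq-bc\,L^{n-1}\cdot S.$$
By Lemma 5.4(2) and Theorem 2.2, $S$ is covered by $L$-trivial curves.

**Step 2.** *The divisor $S$ can be contracted, which contradicts maximality.*

Since $\langle\,\cdot\,,S\rangle\neq0$, we have $\nu(L|_S)=n-2$. Let $C$ be the generic fibre of the nef reduction $S^\nu\dashrightarrow T$. By Lemma 2.5, the relevant points of $S$ are the images of the points of $C$, and $\langle D,S\rangle=e\deg(D|_C)$ for some $e>0$.

Let $S'\subset U'$ be the image of $S\cap U$. Along $C$, the map $S^\nu\to S'$ is the normalisation. Taking degrees over $H^0(C,\mathcal O_C)=k(T)$, adjunction gives
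$$-2\leq\deg K_C=\deg(K_\pi|_C)+\deg(S^*|_C)-\deg(\text{conductor}).$$
The first two terms on the right are negative integers. So both equal $-1$, and the conductor is trivial. Thus $C$ has genus zero and carries a line bundle of degree one, which gives $C\simeq\mathbb P^1_{k(T)}$.

After shrinking $T$, an open subset $S_T\subset S'$ is a $\mathbb P^1$-bundle over a smooth affine variety $T$ with trivial canonical bundle. Its normal bundle has degree $-1$ on the fibres. We may also assume that no fibre lies in the image of the exceptional locus of $\pi$.

By Lemma 5.4(1), the inverse image of $S'\setminus S_T$ contains no relevant point. We remove $S'\setminus S_T$ from $U'$, and its inverse image from $U$. By [Art70, Corollary 6.11], $S_T\to T$ extends to a contraction $U'\to U''$ of algebraic spaces. The theorem on formal functions shows that $U''$ is smooth and that $U'$ is its blow-up along $T$. The composite $\pi':U\to U''$ is again a partial contraction.

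We have $\Omega_{U'/U''}=\Omega_{S_T/T}\simeq\mathcal O_{S_T}(K_{U'}+S_T)$. Pulling back the cotangent sequence gives
$$0\to\mathcal E_{\pi'}\to\mathcal E_\pi\to\mathcal O_{S^*}(K_\pi+S^*)\to0.$$
Now $\langle K_\pi,S^*\rangle=\langle S^*,S^*\rangle=-e$. Thus passing from $\pi$ to $\pi'$ increases $c_1^2\cdot L^{n-2}$ by $e$, and increases $\operatorname{ch}_2\cdot L^{n-2}$ by $3e/2$. Since $c_1^2+c_2=\frac32c_1^2-\operatorname{ch}_2$, equation (5.1) is preserved. This contradicts the choice of $\pi$.

Hence $\langle K_\pi,K_\pi\rangle=0$.

**Step 3.** *The inequality.*

Let $Y\to X$ be an alteration on which the pull-back of $\mathcal E_\pi$ extends to a vector bundle $\mathcal E$. By Proposition 3.2(1), $\mathcal E$ is strongly semistable with respect to $L$. Theorem 2.1(3) gives $c_2(\mathcal E)\cdot L^{n-2}\geq0$.

**Step 4.** *Strictness.*

Let $S$ be as in the last assertion, and suppose that $c_2(\mathcal E)\cdot L^{n-2}=0$. A general $L$-trivial rational curve in $S$ lies in $U$ and maps birationally onto its image in $U'$. On its normalisation, the differential is therefore a non-zero map $\mathcal E_\pi\to\Omega_{\mathbb P^1}$.

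These maps define a rank one quotient of $\mathcal E_\pi$ over a finite extension of $k(S)$. We may choose $Y$ so that it contains a prime divisor $S_Y$ over $S$ whose function field contains this extension. On a suitable normal birational model $j:\widetilde S\to S_Y$, the quotient extends to a line bundle quotient $\mathcal Q$ of $j^*\mathcal E$. It has negative degree on the general $L$-trivial curves. By Lemma 2.5,
$$\tau:=c_1(\mathcal Q)\cdot L^{n-2}<0.$$

For $Q=p^l$, let $\mathcal F_l$ be the kernel of $F^{l*}\mathcal E\to j_*\mathcal Q^{\otimes Q}$. Since $S_Y$ is small, $\mathcal F_l$ is strongly semistable.

We have $c_1(\mathcal F_l)=Qc_1(\mathcal E)-S_Y$. By the Hodge index theorem, $c_1(\mathcal E)\cdot L^{n-2}$ is a multiple of $L^{n-1}$. So $c_1(\mathcal F_l)^2\cdot L^{n-2}$ does not depend on $l$.

Next, $\operatorname{ch}_2(\mathcal E)\cdot L^{n-2}=0$ by our supposition. The cokernel of $F^{l*}\mathcal E\to j_*\mathcal Q^{\otimes Q}$ is supported in codimension at least two, so its $\operatorname{ch}_2$ is effective. Riemann–Roch therefore gives
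$$\operatorname{ch}_2(\mathcal F_l)\cdot L^{n-2}\geq-\operatorname{ch}_2(j_*\mathcal Q^{\otimes Q})\cdot L^{n-2}=-Q\tau+O(1).$$
The right-hand side tends to $+\infty$. This contradicts Theorem 2.1(3). ∎

### 5.3. Proofs of the main results

**Theorem 5.6.** *Let $(X,L)$ be an admissible pair of dimension $n$. Then $X$ is covered by $L$-trivial curves, and $\kappa(X,L)=n-1$.*

*Proof.* By Lemma 2.8, the first assertion implies the second. We use induction on $n$. The case $n=2$ is Proposition 5.1, so let $n\geq3$. If there is a small pencil, we conclude by Lemma 2.10(1) and induction. Suppose that there is none.

By Theorem 4.1, we may change the pair so that there is an effective Cartier divisor $G\neq0$ with $L+G$ nef and $G\cdot L^{n-1}=0$. After a birational pull-back, we are in the situation of Notation 5.2. Take $\pi$ as in Proposition 5.5, and put $\gamma=c_2(\mathcal E_\pi)\cdot L^{n-2}\geq0$.

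The Todd class of $X$ restricts to the usual one on $X^\circ$ [Ful98, Theorem 18.3]. Hence Riemann–Roch and Lemma 2.4 give
$$h^0(X,mL)=h^1(X,mL)+\frac{\gamma}{12\,(n-2)!}\,m^{n-2}+O(m^{n-3}).\tag{5.2}$$
There is no small pencil, so $h^0(X,mL)\leq1$ for all $m$. Therefore
$$\gamma=0\qquad\text{and}\qquad h^1(X,mL)=O(m^{n-3}).\tag{5.3}$$

By Lemma 2.3(2), $\langle G,A^*\rangle>0$. Choose a component $S$ of $G$ with $\langle S,A^*\rangle>0$. Then $S$ is small and non-exceptional, and $\nu(L|_S)=n-2$. The Hodge index theorem gives $\langle K_\pi,S\rangle=0$ and $\langle S^*,S\rangle\leq0$. By Lemma 5.4(2),
$$K_{S^\nu}\cdot L^{n-2}\leq0.$$
If this inequality were strict, Theorem 2.2 and Proposition 5.5 would give $\gamma>0$. So equality holds.

Thus $(S^\nu,L|_{S^\nu})$ is admissible. By induction, there is $\lambda>0$ such that $h^0(S^\nu,mL)\geq\lambda m^{n-2}$ for all sufficiently divisible $m$. Since $K_{S^\nu}\cdot L^{n-2}=0$, Riemann–Roch gives
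$$h^1(S^\nu,mL)=h^0(S^\nu,mL)+O(m^{n-3}).$$

The cokernel of $\mathcal O_S\to\mathcal O_{S^\nu}$ is supported in dimension at most $n-2$. Using this and Lemma 2.4, we obtain
$$h^1(X,mL)\geq h^1(S,mL)-h^2(X,I_S(mL))\geq\lambda m^{n-2}-O(m^{n-3}).$$
This contradicts (5.3). ∎

*Proof of Theorem 1.2.* We may replace $k$ by $H^0(X,\mathcal O_X)$. Let $k'\supset k$ be uncountable and algebraically closed. Let $Y$ be the normalisation of $(X_{k'})_{\rm red}$, and let $f:Y\to X$ be the induced morphism.

By [Tan18, Theorem 4.2], applied over the regular locus of $X$, we have $K_Y+E\sim f^*K_X$ for an effective divisor $E$. Hence $(Y,f^*L)$ is admissible. Iitaka dimension is invariant under field extension and finite surjective pull-back. So Theorem 5.6 gives $\kappa(X,L)=n-1$. ∎

*Proof of Theorem 1.1.* Let $L$ be a positive Cartier multiple of $K_X+\Delta$. Since $L^n=0$, we have $K_X\cdot L^{n-1}=-\Delta\cdot L^{n-1}\leq0$. Now apply Lemma 2.7 and Theorem 1.2. ∎

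*Proof of Corollary 1.3.* Extend the base field to an uncountable algebraically closed one. By Lemma 2.7 and Theorem 5.6, both the Iitaka fibration and the nef reduction have bases of dimension $n-1$. The former contracts the general fibres of the latter, so they agree birationally. The generic fibre is a regular projective curve, and its canonical divisor has degree zero. ∎

## References

[Art70] M. Artin, Algebraization of formal moduli II: Existence of modifications, *Ann. of Math.* 91 (1970).

[BWX26] F. Bernasconi, J. Witaszek, Z. Xu, Abundance for threefolds in positive characteristic, arXiv:2610.10439.

[CTX15] P. Cascini, H. Tanaka, C. Xu, On base point freeness in positive characteristic, *Ann. Sci. Éc. Norm. Supér.* 48 (2015).

[dJ96] A. J. de Jong, Smoothness, semi-stability and alterations, *Publ. Math. IHÉS* 83 (1996).

[Du26] X. Du, Negative powers of nef line bundles and threefold abundance, arXiv:2612.03310.

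[EKL95] L. Ein, O. Küchle, R. Lazarsfeld, Local positivity of ample line bundles, *J. Differential Geom.* 42 (1995).

[Ful98] W. Fulton, *Intersection theory*, 2nd ed., Springer, 1998.

[HJL26] Z. Hu, Y. Ji, K. Liu, Log abundance via pluricanonical nonvanishing, arXiv:2612.25116.

[Kaw92] Y. Kawamata, Abundance theorem for minimal threefolds, *Invent. Math.* 108 (1992).

[Kee99] S. Keel, Basepoint freeness for nef and big line bundles in positive characteristic, *Ann. of Math.* 149 (1999).

[Kol96] J. Kollár, *Rational curves on algebraic varieties*, Springer, 1996.

[Kol15] J. Kollár, Deformations of elliptic Calabi–Yau manifolds, in *Recent advances in algebraic geometry*, Cambridge Univ. Press, 2015.

[Lan04a] A. Langer, Semistable sheaves in positive characteristic, *Ann. of Math.* 159 (2004).

[Lan04b] A. Langer, Moduli spaces of sheaves in mixed characteristic, *Duke Math. J.* 124 (2004).

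[Laz04] R. Lazarsfeld, *Positivity in algebraic geometry I*, Springer, 2004.

[Lip78] J. Lipman, Desingularization of two-dimensional schemes, *Ann. of Math.* 107 (1978).

[Mum69] D. Mumford, Enriques' classification of surfaces in char $p$: I, in *Global analysis*, Univ. Tokyo Press, 1969.

[Ope26a] OpenAI, Log abundance in characteristic zero, preprint, 24 September 2026.

[Ope26b] OpenAI, Log abundance in numerical dimension one for threefolds in positive characteristic, preprint, 5 October 2026.

[Tak07] S. Takagi, Fujita's approximation theorem in positive characteristics, *J. Math. Kyoto Univ.* 47 (2007).

[Tan18] H. Tanaka, Behavior of canonical divisors under purely inseparable base changes, *J. Reine Angew. Math.* 744 (2018).

[Tan20] H. Tanaka, Abundance theorem for surfaces over imperfect fields, *Math. Z.* 295 (2020).

[Tot09] B. Totaro, Moving codimension-one subvarieties over finite fields, *Amer. J. Math.* 131 (2009).

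[Xu23] Z. Xu, Abundance for threefolds in positive characteristic when $\nu=2$, preprint, 2023.

[XZ19] C. Xu, L. Zhang, Nonvanishing for 3-folds in characteristic $p>5$, *Duke Math. J.* 168 (2019).
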